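# Complex projective groups need not occur in characteristic $p$

Claude

*Autonomous unpublished manuscript*

## §1 Fibrations and the pro-$\ell$ fundamental group

This section fixes the notation and shows that the pro-$\ell$ fundamental group carries fibrations over curves from characteristic $0$ to any characteristic other than $\ell$.

Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. Varieties are integral. We write $H^i(Y)$ for $H^i_{\text{ét}}(Y,\mathbf Q_\ell)$ and trivialize Tate twists. The pro-$\ell$ and prime-to-$p$ completions of a group $\Gamma$ are denoted by $\Gamma^{(\ell)}$ and $\Gamma^{(p')}$. The corresponding quotients of $\pi_1^{\text{ét}}(Y)$ are denoted by $\pi^{(\ell)}(Y)$ and $\pi^{(p')}(Y)$. A group is called *projective* if it is the fundamental group of a smooth complex projective variety. Equivalently, by the Lefschetz theorem, it is the fundamental group of such a surface.

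Arapura [A1] studied the class $\mathcal P(p)$ of groups $\pi^{(p')}(Y)$, where $Y$ is smooth and projective over an algebraically closed field of characteristic $p$. He showed that several restrictions on Kähler groups remain true for this class. For a projective group $\Gamma$, put
$$
\operatorname{Bad}(\Gamma)=\{\,p \mid \Gamma^{(p')}\notin \mathcal P(p)\,\}.
$$
This set is finite, by spreading out and Grothendieck's specialization theorem [SGA1, X.3.9]. Bad reduction of one variety does not put $p$ in $\operatorname{Bad}(\Gamma)$, because an unrelated variety may have the same group. For example, the set is empty for surface groups, and for finite groups by Serre [S].

To our knowledge, it has been open whether $\operatorname{Bad}(\Gamma)$ can be non-empty. The closest earlier results go in the opposite direction. They give varieties in characteristic $p$ whose étale fundamental group [ESS] or cohomology ring [HZ] does not occur in characteristic $0$, or which are not dominated by a liftable variety [D]. We prove in Theorem 3.6 that $\operatorname{Bad}(\Gamma)$ can be any finite set of primes, and that for any $\ell\ne p$ the pro-$\ell$ completion can already fail to occur.

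We use two standard facts.

(a) We have $H^1(Y)=\operatorname{Hom}(\pi^{(\ell)}(Y),\mathbf Q_\ell)$. The map $H^2(\pi^{(\ell)}(Y),\mathbf Z/\ell^s)\to H^2(Y,\mathbf Z/\ell^s)$ is injective by the Hochschild–Serre sequence, since the maximal pro-$\ell$ covering has no $H^1$ with these coefficients. Hence the kernel of the cup product $\wedge^2H^1(Y)\to H^2(Y)$ depends only on $\pi^{(\ell)}(Y)$. An open normal subgroup of $\pi^{(\ell)}(Y)$ is the pro-$\ell$ fundamental group of the corresponding covering.

(b) If $Y$ is normal and proper, then $H^1(Y)=H^1(\operatorname{Alb}Y)$. A linear map between first cohomology groups of abelian varieties is called *algebraic* if it comes from a morphism in the isogeny category. A subspace is called algebraic if it is the image of such a map. By Poincaré reducibility, kernels of algebraic maps and intersections of algebraic subspaces are algebraic, and a map with algebraic graph is algebraic.

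A *fibration* is a morphism $f:Y\to D$ onto a smooth projective curve such that $f_*\mathcal O_Y=\mathcal O_D$. The first lemma is an $\ell$-adic form of the theorem of Castelnuovo and de Franchis (compare [C]).

**Lemma 1.1.** *Let $Y$ be a normal proper variety over $k$ and $W\subset H^1(Y)$ a subspace of dimension at least $2$.*

1. *If $W$ is algebraic and $\wedge^2W\to H^2(Y)$ has rank at most $1$, then $W\subset f^*H^1(D)$ for some fibration $f:Y\to D$.*
2. *If $f:Y\to D$ is a fibration and $W\subset f^*H^1(D)$, then*
$$f^*H^1(D)=\{\,v\in H^1(Y)\mid v\cup w=0\text{ for some }0\ne w\in W\,\}.$$
3. *A fibration $f:Y\to D$ onto a curve of positive genus is determined, up to an isomorphism of $D$, by the subspace $f^*H^1(D)$.*

*Proof.* (1) Write $W=a^*H^1(A)$, where $a:Y\to A$ is a morphism to an abelian variety. The image of $\wedge^2W$ is spanned by a single product $w_1\cup w_2$, whose square is zero. Hence $a^*H^4(A)=0$. In particular the pull-back of an ample class has square zero, so $a(Y)$ is a curve. We take for $f$ the Stein factorization of $a$.

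(2) Since $\dim H^2(D)=1$ and $\dim W\ge2$, the left side is contained in the right side. For the converse, Chow's lemma allows us to assume that $Y$ is projective, of dimension $d\ge2$, with a very ample class $L$.

Suppose that $v\cup w=0$ with $0\ne w\in W$. By Poincaré duality on $D$, we get $v\cup c_1(F)=0$ for a fiber $F$. For general choices, $F\cdot L^{d-2}$ is supported on an irreducible curve. Let $T$ be its normalization. Then $\int_Tv\cup v'=0$ for all $v'\in H^1(Y)$.

The image of $H^1(Y)$ in $H^1(T)$ is the rational Tate module of an abelian subvariety of $\operatorname{Jac}T$, so the cup product is non-degenerate on it. Therefore $v|_T=0$, and $v$ comes from $A'=\operatorname{coker}(\operatorname{Jac}T\to\operatorname{Alb}Y)$.

Let $M$ be the pull-back to $Y$ of an ample class on $A'$. Since $Y\to A'$ contracts $T$, we have $M\cdot F\cdot L^{d-2}=0$. All fibers are numerically equivalent, so $Y\to A'$ contracts each of them. By the rigidity lemma it factors through $D$, and $v\in f^*H^1(D)$.

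(3) Products of elements of $f^*H^1(D)$ span $f^*H^2(D)$. A curve in $Y$ is contracted by $f$ if and only if this space restricts to zero on it. By the rigidity lemma, a fibration is determined by the curves it contracts. ∎

The next proposition is a form of the theorem of Siu [Si] and Beauville [C, Appendix]. Van Dobben de Bruyn [D] proved a pro-$\ell$ form of that theorem in characteristic $0$, and used it to lift fibrations from characteristic $p$. We need to move them the other way. The use of a general character of the base curve is taken from Beauville [B].

**Proposition 1.2.** *Let $X$ be a smooth complex projective variety and $Y$ a normal proper variety over $k$. Suppose that $\pi^{(\ell)}(Y)\simeq\pi^{(\ell)}(X)$, and identify $H^1(Y)$ with $H^1(X)$ accordingly. For every fibration $f:X\to C$ onto a curve of genus at least $2$, there is a fibration $h:Y\to D$ with $h^*H^1(D)=f^*H^1(C)$.*

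*Proof.* First we show that
$$
f^*:H^1(C,\chi)\longrightarrow H^1(X,\chi) \tag{1.1}
$$
is an isomorphism for all but finitely many characters $\chi:\pi_1(C)\to\mathbf C^\times$. It is always injective. Let $C^\circ$ be a dense open set over which $f$ is smooth, and put $X^\circ=f^{-1}(C^\circ)$. The local system $R^1f_*\mathbf C$ on $C^\circ$ has finite length, so $H^0(C^\circ,R^1f_*\mathbf C\otimes\chi)=0$ for all but finitely many $\chi$. For these $\chi$, the Leray sequence gives
$$H^1(X,\chi)\subset H^1(X^\circ,\chi)=H^1(C^\circ,\chi).$$
A small loop around a component of $f^{-1}(c)$ maps to a non-zero multiple of a loop around $c$. Hence a class on $C^\circ$ which extends to $X$ has no residues, and it extends to $C$.

We can therefore choose $\chi\ne1$, of $\ell$-power order, such that (1.1) is an isomorphism for all its Galois conjugates. Let $C_1\to C$ be the cyclic étale covering defined by $\chi$, with group $\Delta$. Let $X_1\to X$ and $Y_1\to Y$ be the corresponding coverings, and $f_1:X_1\to C_1$ the induced fibration. By (a), there is a $\Delta$-equivariant identification $H^1(X_1)=H^1(Y_1)$ which preserves the kernel of the cup product.

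Let $e\in\mathbf Q[\Delta]$ be the idempotent of the faithful characters, and put $W=eH^1(X_1)$. By the choice of $\chi$, we have $W\subset f_1^*H^1(C_1)$. Also $\dim W\ge\dim H^1(C,\chi)\ge2$. As a subspace of $H^1(Y_1)$, it is algebraic, because $\Delta$ acts on $Y_1$.

Lemma 1.1 (1) gives a fibration $h_1:Y_1\to D_1$ with $W\subset h_1^*H^1(D_1)$. Applying Lemma 1.1 (2) on both $X_1$ and $Y_1$, we get
$$h_1^*H^1(D_1)=f_1^*H^1(C_1).$$
This subspace is stable under $\Delta$, so $\Delta$ acts on $D_1$ by Lemma 1.1 (3). Taking invariants, we see that $h:Y\to D_1/\Delta$ has the required property. ∎

## §2 A projective group attached to a curve with automorphisms

Let $C$ be a smooth projective curve of genus $g\ge2$ over $\bar{\mathbf Q}\subset\mathbf C$, with Jacobian $J$. Let $G\ne1$ be an $\ell$-group of automorphisms of $C$.

**Definition.** The pair $(C,G)$ *occurs in characteristic $p\ne\ell$* if there are a smooth projective curve $D$ with an action of $G$, over an algebraically closed field of characteristic $p$, and a $G$-equivariant isomorphism $H^1(C)\simeq H^1(D)$ which carries algebraic endomorphisms to algebraic endomorphisms.

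**Remark 2.1.** In this situation $G$ acts faithfully on $D$, since it does so on $H^1(C)$. The curves $C/G$ and $D/G$ have the same genus. The action is tame, so the Lefschetz formula shows that each element $\gamma\ne1$ has equally many fixed points on $C$ and on $D$. All stabilizers are cyclic. Hence, for each cyclic subgroup $I\ne1$, the two curves have equally many points with stabilizer $I$.

We construct a projective group whose pro-$\ell$ completion can occur only in those characteristics where $(C,G)$ occurs. The construction combines three known devices:

1. fibers of sum maps on products of curves, as in [DPS] and [Ll];
2. Voisin's encoding of an endomorphism by the relative position of subspaces [V];
3. the Godeaux–Serre construction [S].

Endomorphisms of Jacobians also provide the obstruction in [D].

**Lemma 2.2.** *Let $C$ be a smooth projective curve of genus $g\ge2$ over any algebraically closed field, and let $r\ge2g+2$. The sum map $\sigma_r:C^r\to\operatorname{Pic}^r(C)$ is flat. Its fibers are integral, and their singular loci have codimension at least $3$.*

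*Proof.* The map is the composite of the finite flat map $C^r\to\operatorname{Sym}^rC$ and a projective bundle. It fails to be smooth at $(u_1,\dots,u_r)$ exactly when a non-zero regular differential vanishes at all $u_i$. Such points form a set of dimension at most $g-1$, while the fibers have pure dimension $r-g\ge g+2$.

The fibers are local complete intersections, so they are normal. In particular the finite part of the Stein factorization of $\sigma_r$ is étale. It is trivial because $\pi_1(C^r)\to\pi_1(\operatorname{Pic}^r(C))$ is surjective. Thus the fibers are connected, hence integral. ∎

Put $m=2g+3$. Fix a finite set $\Theta\subset\operatorname{End}(J)$ which contains $0,1,-1$, spans $\operatorname{End}(J)\otimes\mathbf Q$, and is stable under conjugation by $G$. Put $P=\operatorname{Pic}^m(C)\times J$ and
$$
Z=\bigl\{\,(s,x,(\mathbf u_\theta))\in P\times (C^m)^{\Theta}\ \bigm|\ \sigma_m(\mathbf u_\theta)=s+\theta x\ \text{ for all }\theta\in\Theta\,\bigr\}.
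$$
An element $\gamma\in G$ acts on $Z$. It sends $(s,x)$ to $(\gamma s,\gamma x)$ and places $\gamma\mathbf u_\theta$ in the position $\gamma\theta\gamma^{-1}$. By Lemma 2.2, the map $Z\to P$ is flat with integral fibers. So $Z$ is a projective variety, and the complement of its smooth locus $U$ has codimension at least $3$.

Let $\mathbf P$ be the projective space of three copies of the regular representation of $G$. Let $\mathbf P^\circ$ be the open set on which $G$ acts freely. Its complement has codimension at least $3|G|/2\ge3$, so $\mathbf P^\circ$ is simply connected. We define
$$
Q=(Z\times\mathbf P)/G,\qquad Q^\circ=(U\times\mathbf P^\circ)/G,\qquad \Gamma=\pi_1(Q^\circ(\mathbf C)).
$$

Embed $Q$ in a projective space, and let $X$ be a general linear section of dimension $2$. It is a smooth projective surface contained in $Q^\circ$. A general linear section of dimension at least $2$ of a smooth complex quasi-projective variety has the same fundamental group [GM, Part II, 1.2]. Thus $\pi_1(X)=\Gamma$. The inverse image $\tilde X\subset U\times\mathbf P^\circ$ of $X$ is a connected étale $G$-covering, and $\pi_1(\tilde X)=\pi_1(U)$.

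Let $f_{\theta,i}:\tilde X\to C$ be the $i$-th coordinate of $\mathbf u_\theta$. The map $f_{0,1}$ is $G$-equivariant. We identify $H^1(C)$, $H^1(J)$ and $H^1(\operatorname{Pic}^m(C))$ in the usual way.

**Lemma 2.3.**

1. *Each $f_{\theta,i}$ is a fibration.*
2. *For $v_{\theta,i}\in H^1(C)$, we have $\sum f_{\theta,i}^*v_{\theta,i}=0$ if and only if $v_{\theta,i}=v_\theta$ is independent of $i$ and*
$$
\sum_\theta v_\theta=0,\qquad \sum_\theta\theta^*v_\theta=0. \tag{2.1}
$$

*Proof.* (1) Let $Z_c$ be the fiber of the corresponding coordinate $Z\to C$ over a point $c$. By Lemma 2.2 for $r=m-1$ and $r=m$, the map $Z_c\to P$ is flat with integral fibers. So $Z_c\times\mathbf P$ is irreducible. Call its dimension $d$. The fiber of $f_{\theta,i}$ over $c$ is cut out in it by $d-1$ sections of an ample line bundle. It is therefore non-empty and connected [FL, Theorem 2.1].

(2) We may compute in $H^1(U)$. A dominant morphism of smooth varieties induces an injection on $H^1$.

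The space of relations is stable under permutations of the coordinates of $\mathbf u_\theta$. If a relation had $v_{\theta,i}\ne v_{\theta,j}$, subtracting its image under the transposition would give a non-zero relation involving only these two coordinates. This is impossible, since they define a dominant map $U\to C\times C$.

If $v_{\theta,i}=v_\theta$ for all $i$, the sum is the pull-back of $(\sum v_\theta,\sum\theta^*v_\theta)\in H^1(P)$ under the dominant map $U\to P$. This gives (2.1). ∎

**Proposition 2.4.** *Let $\Gamma'$ be a projective group and $Y$ a normal proper variety over $k$, where $k$ has characteristic $p\ne\ell$. If $\pi^{(\ell)}(Y)\simeq(\Gamma\times\Gamma')^{(\ell)}$, then $(C,G)$ occurs in characteristic $p$.*

*Proof.* Write $\Gamma'=\pi_1(X')$ with $X'$ smooth and projective. Let $\tilde Y\to Y$ be the $G$-covering corresponding to $\tilde X\times X'\to X\times X'$. By Proposition 1.2, the fibrations $f_{\theta,i}$ give fibrations $\tilde Y\to D_{\theta,i}$ together with identifications $H^1(D_{\theta,i})=H^1(C)$. By Lemma 1.1 (3), the group $G$ acts on $D=D_{0,1}$, and the identification $H^1(D)=H^1(C)$ is equivariant.

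Put $V_\theta=H^1(D_{\theta,1})$. Each $V_\theta$ equals $H^1(C)$ as a vector space. In the rest of the proof, the word algebraic refers to the Jacobians of the curves over $k$.

The kernel of $\bigoplus H^1(D_{\theta,i})\to H^1(\tilde Y)$ is algebraic. By Lemma 2.3, its projection to $\bigoplus_\theta V_\theta$ is the subspace $R$ defined by (2.1). So $R$ is algebraic. We have
$$
R\cap(V_0\oplus V_1\oplus V_{-1})=\{(-2v,\,v,\,v)\},
$$
and hence the identity $V_1\to V_0$ is algebraic. For $\theta\ne0,\pm1$ we have
$$
R\cap(V_0\oplus V_1\oplus V_\theta)=\{(\theta^*v-v,\,-\theta^*v,\,v)\}.
$$
Hence $\theta^*-1:V_\theta\to V_0$ and $\theta^*:V_\theta\to V_1$ are algebraic. It follows that both $\theta^*$ and the identity are algebraic as maps $V_\theta\to V_0$. Therefore $\theta^*$ is an algebraic endomorphism of $V_0=H^1(D)$. Since $\Theta$ spans $\operatorname{End}(J)\otimes\mathbf Q$, the proposition follows. ∎

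We say that $C$ has *good reduction above $p$* if it has a smooth projective model over the integers of $\bar{\mathbf Q}_p$ for at least one embedding $\bar{\mathbf Q}\to\bar{\mathbf Q}_p$.

**Proposition 2.5.** *If $p\ne\ell$ and $C$ has good reduction above $p$, then $p\notin\operatorname{Bad}(\Gamma)$.*

*Proof.* Take a smooth projective model of $C$ over a complete discrete valuation ring $\mathcal O$ with residue field $\bar{\mathbf F}_p$. After a finite extension of $\mathcal O$, the group $G$ acts on this model and the elements of $\Theta$ act on its Jacobian.

The construction above then gives a projective $\mathcal O$-scheme $\mathcal Q$ and an open subscheme $\mathcal Q^\circ$ which is smooth over $\mathcal O$. By Lemma 2.2, the complement of $\mathcal Q^\circ$ has codimension at least $3$ in both fibers. The geometric generic fiber of $\mathcal Q^\circ$ is a base change of $Q^\circ$. In characteristic $0$, the étale fundamental group is invariant under extension of algebraically closed fields, so this fiber has fundamental group $\hat\Gamma$.

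Choose a linear section $\mathcal X\subset\mathcal Q$ of relative dimension $2$ which is general in both fibers. This is possible because the lifts of a point of the special fiber of a Grassmannian are Zariski dense in its generic fiber. Then $\mathcal X\subset\mathcal Q^\circ$ is smooth and projective over $\mathcal O$, and its geometric generic fiber is connected with fundamental group $\hat\Gamma$. By the specialization theorem, its special fiber has prime-to-$p$ fundamental group $\Gamma^{(p')}$. ∎

The prime $p=\ell$ is handled by a wreath product. That wreath products preserve projectivity was observed in [A2].

**Corollary 2.6.** *The group $\Gamma(C,G)=\Gamma^{\ell}\rtimes\mathbf Z/\ell$, where $\mathbf Z/\ell$ permutes the $\ell$ factors cyclically, is projective and has the following properties.*

1. *Suppose that $(C,G)$ does not occur in characteristic $p\ne\ell$. Then for every projective group $\Gamma'$, the group $(\Gamma(C,G)\times\Gamma')^{(\ell)}$ is not the pro-$\ell$ fundamental group of a normal proper variety over an algebraically closed field of characteristic $p$.*
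2. *If $p=\ell$, or if $C$ has good reduction above $p$, then $p\notin\operatorname{Bad}(\Gamma(C,G))$.*

*Proof.* Over any algebraically closed field, every finite group acts freely on a simply connected smooth projective surface [S]. Let $M$ be such a surface for $\mathbf Z/\ell$. For a smooth projective variety $Y$, the quotient $(Y^\ell\times M)/(\mathbf Z/\ell)$ has fundamental group $\pi_1(Y)^\ell\rtimes\mathbf Z/\ell$. This proves projectivity. Together with Proposition 2.5, it proves (2) for $p\neq\ell$.

For (1), pass to the covering corresponding to $\Gamma\times(\Gamma^{\ell-1}\times\Gamma')$ and apply Proposition 2.4.

It remains to treat $p=\ell$. A finite quotient of $\Gamma(C,G)$ of order prime to $\ell$ kills $\mathbf Z/\ell$. The commuting copies of $\Gamma$ then have the same image, so the quotient is abelian. Thus $\Gamma(C,G)^{(\ell')}=(\Gamma^{\rm ab})^{(\ell')}$. The group $\Gamma^{\rm ab}$ is finitely generated of even rank. Its prime-to-$\ell$ completion is realized in characteristic $\ell$ by the product of an abelian variety and a variety with finite fundamental group. ∎

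## §3 Proof of the main theorem

We now look for pairs $(C,G)$ which do not occur in a given characteristic. A curve given by an affine equation means its smooth projective model.

**Lemma 3.1.** *Let $k$ have characteristic $p\ne\ell$, and let $n>\max(p,4)$ be a power of $\ell$.*

1. *The curve $F_n:z^n=x(x-1)$ over $k$ is not ordinary.*
2. *There is a finite field $\mathbf F_q$, depending only on $p$ and $n$, which contains every $\mu\in k-\{0,1\}$ such that the curve $C_\mu:y^n=(t-1)(t-\mu)/t$ is not ordinary.*

*Proof.* (1) The regular differentials on $F_n$ have the basis $z^{i-1}dz/(2x-1)$, where $0<i<n/2$. For a primitive $n$-th root of unity $\zeta$, the automorphism $z\mapsto\zeta z$ multiplies the $i$-th of them by $\zeta^i$. The Cartier operator commutes with this automorphism and is $p^{-1}$-linear. If it were bijective, the set $\{i\mid0<i<n/2\}\subset\mathbf Z/n$ would be stable under multiplication by $p$. But the least positive $i$ with $ip\ge n/2$ satisfies $i<n/4+1<n/2$ and $ip<n$.

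(2) The equation
$$
t^2-\bigl(y^n+(1+\mu)v^n\bigr)t+\mu v^{2n}=0
$$
defines a flat family, over the $\mu$-line over $\mathbf F_p$, of double coverings of the projective line with coordinates $(y:v)$. Its fibers have arithmetic genus $n-1$. For $\mu\ne0,1$ the fiber is $C_\mu$, which has genus $n-1$.

For $\mu=0$ the fiber consists of two rational curves meeting transversally at $n$ points, so Frobenius is bijective on its $H^1(\mathcal O)$. Hence the determinant of the Hasse–Witt matrix is a non-zero polynomial in $\mathbf F_p[\mu]$. We take a field $\mathbf F_q$ containing its roots. ∎

**Proposition 3.2.** *For any distinct primes $p$ and $\ell$, there is a pair $(C,G)$, with $G$ an $\ell$-group, which does not occur in characteristic $p$.*

*Proof.* Take $n$ and $q$ as in Lemma 3.1, and put $\Sigma=\{0,1,\dots,q,\infty\}\subset\mathbf P^1(\mathbf Q)$. Let $C\to\mathbf P^1$ be the maximal abelian covering of exponent $n$ unramified outside $\Sigma$. Its group $G$ is generated by inertia generators $e_b$ $(b\in\Sigma)$, with the relations $ne_b=0$ and $\sum e_b=0$.

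Suppose that $(C,G)$ occurs in characteristic $p$, with a curve $D$. By Remark 2.1, we have $D/G\simeq\mathbf P^1$, and the branch points are distinct points $a_b$ $(b\in\Sigma)$ with inertia groups $\langle e_b\rangle$. We normalize them by $a_0=0$, $a_1=1$, $a_\infty=\infty$.

The canonical inertia generators of $D\to\mathbf P^1$ have the form $u_be_b$ with $u_b\in(\mathbf Z/n)^\times$. Their sum is zero, so all $u_b$ are equal. By Kummer theory, for any surjection $\chi:G\to\mathbf Z/n$, the curve $D/\ker\chi$ is given by
$$
y^n=\prod_{b\ne\infty}(x-a_b)^{\chi(e_b)}.
$$
The same formula with $a_b=b$ describes $C/\ker\chi$.

Let $\psi$ take the values $1,1,-2$ on $e_0,e_1,e_\infty$. For $1\le j<q$, let $\chi_j$ take the values $1,-1,1,-1$ on $e_{j-1},e_j,e_{j+1},e_\infty$. All other values are zero. Then $C/\ker\psi$ and $D/\ker\psi$ are the curve $F_n$ over the respective fields. Moreover
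$$
C/\ker\chi_j\simeq C_{-1},\qquad D/\ker\chi_j\simeq C_{\mu_j},\qquad \mu_j=\frac{a_{j+1}-a_j}{a_{j-1}-a_j}.
$$

On $C_{-1}$ we have $(2t-y^n)^2=y^{2n}+4$. Setting $z=y^2$, we see that it maps onto the curve $w^2=z^n+4$, which is isomorphic to $F_n$ over $\bar{\mathbf Q}$. Thus an algebraic endomorphism of $H^1(C)$ maps $H^1(C)^{\ker\psi}$ injectively into $H^1(C)^{\ker\chi_j}$.

The same then holds for $D$. So in characteristic $p$, the Jacobian of $F_n$ is an isogeny factor of the Jacobian of $C_{\mu_j}$. By Lemma 3.1, the curve $C_{\mu_j}$ is not ordinary, and $\mu_j\in\mathbf F_q$. By induction on $j$, all of $a_0,\dots,a_q$ lie in $\mathbf F_q$. This is impossible, since they are $q+1$ distinct elements. ∎

To prescribe the set of bad primes exactly, we also need good reduction at all the other primes. For this we use elliptic curves with complex multiplication, and the following consequence of the Ramanujan bound.

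**Lemma 3.3.** *Let $N\ge1$, and let $p$ and $r$ be distinct primes greater than $48N$. The quotients of a supersingular elliptic curve $E_0/\bar{\mathbf F}_p$ by its subgroups of order $r$ have at least $N$ distinct $j$-invariants.*

*Proof.* Consider real functions on the set of isomorphism classes of supersingular curves, with the inner product
$$\langle\varphi,\varphi'\rangle=\sum_E\varphi(E)\varphi'(E)/w_E,\qquad w_E=|\operatorname{Aut}E|/2\le3.$$
The mass formula gives $\langle1,1\rangle=(p-1)/12$. Put $(T_r\varphi)(E)=\sum_\Lambda\varphi(E/\Lambda)$, where $\Lambda$ runs over the subgroups of order $r$. This operator is self-adjoint and acts by $r+1$ on constants. By the theorem of Eichler and Shimura, it has norm at most $2\sqrt r$ on their orthogonal complement (see [P]).

Let $\varphi$ be the characteristic function of the set of classes $E_0/\Lambda$, and let $\nu$ be the size of this set. Splitting $\varphi$ into a constant and a function orthogonal to the constants, we get
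$$
r+1=(T_r\varphi)(E_0)\le(r+1)\frac{12\nu}{p-1}+2\sqrt{3r\nu}.
$$
If $\nu<N$, the right side is less than $(r+1)/4+r/2$, which is absurd. ∎

**Proposition 3.4.** *Let $S$ be a non-empty finite set of odd primes. There is a pair $(C,G)$, with $G$ a $2$-group, such that*

1. *$(C,G)$ does not occur in characteristic $p$ for $p\in S$, and*
2. *$C$ has good reduction above every odd prime $p\notin S$.*

*Proof.* Put $N=\max S$. Choose an imaginary quadratic field $K$ with $\mathcal O_K^\times=\{\pm1\}$, in which the primes of $S$ are inert and all other odd primes up to $48N$ split. Choose distinct primes $r_1,\dots,r_N>48N$ which are inert in $K$.

Let $E$ be an elliptic curve over the Hilbert class field $H$ of $K$ with endomorphism ring $\mathcal O_K$. Choose subgroups $\Lambda_i\subset E(\bar{\mathbf Q})$ of order $r_i$. The endomorphism ring of $E_i=E/\Lambda_i$ is the order of conductor $r_i$. Write $E_i$ in Legendre form
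$$
y_i^2=x(x-1)(x-\lambda_i).
$$
The $\lambda_i$ are distinct. Let $C$ be the curve with function field $\bar{\mathbf Q}(x,y_1,\dots,y_N)$, and let $G=(\mathbf Z/2)^N$ be its group over the $x$-line, with the basis $e_1,\dots,e_N$ dual to the $y_i$. The inertia group is generated by $e_1+\dots+e_N$ at $0,1,\infty$, and by $e_i$ at $\lambda_i$.

(1) Suppose that the pair occurs in characteristic $p\in S$, with a curve $D$. By Remark 2.1, $D$ is a covering of $\mathbf P^1$ with the same inertia groups. We may call the branch points $0,1,\infty,\lambda_1',\dots,\lambda_N'$.

The quotient of $D$ corresponding to $E_i$ is the Legendre curve $E_i'$ with parameter $\lambda_i'$. The action of $K$ on $H^1(E_i)\subset H^1(C)$ is by algebraic endomorphisms, so $K\subset\operatorname{End}(E_i')\otimes\mathbf Q$. Since $p$ is inert in $K$, the curve $E_i'$ is supersingular. But the supersingular Legendre parameters are the roots of the Hasse polynomial, which has degree $(p-1)/2<N$. This contradicts the distinctness of the $\lambda_i'$.

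(2) The $j(E_i)$ are algebraic integers, so $\lambda_i$ and $1-\lambda_i$ are units at every place above $p$. It suffices to find a place above $p$ at which the $j(E_i)$ have distinct reductions. The branch points then remain distinct, and $C$ has good reduction by Abhyankar's lemma.

Suppose first that $p$ splits in $K$. Then $p\ne r_i$ for all $i$. By Deuring's theorem [L, Chapter 13], the reduction of $E_i$ is ordinary and has the same endomorphism ring as $E_i$. So any place will do.

Otherwise $p>48N$, and $E$ has supersingular reduction. Fix a place above $p$. For $r_i\ne p$, Lemma 3.3 shows that the quotients of $E$ by subgroups of order $r_i$ have at least $N$ distinct reductions. We can therefore choose subgroups $\Lambda_i'$ of order $r_i$, one after another, such that the $j(E/\Lambda_i')$ have distinct reductions. If $r_i=p$ for some $i$, we begin with that index.

By the main theorem of complex multiplication [L, Chapter 10], the action of $\operatorname{Gal}(\bar{\mathbf Q}/H)$ on the torsion of $E$ surjects onto $(\mathcal O_K/r_1\cdots r_N)^\times/\{\pm1\}$. Since the $r_i$ are inert, some element of this Galois group carries $(\Lambda_i)$ to $(\Lambda_i')$. Composing the chosen embedding with it gives the required place. ∎

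**Proposition 3.5.** *Let $C$ be the curve $w^2=u^6+1$, and let $G$ be generated by $\tau(u,w)=(\omega u,w)$, where $\omega$ is a primitive cube root of unity. Then $C$ has good reduction above every $p\ge5$, and $(C,G)$ does not occur in characteristic $2$.*

*Proof.* The first assertion is clear. The quotient $C/G$ is rational, so $\tau^2+\tau+1=0$ on $H^1(C)$. The involution $u\mapsto-u$ commutes with $\tau$, and its two eigenspaces on $H^1(C)$ have dimension $2$.

Suppose that the pair occurs in characteristic $2$, with a curve $D$. Then the Jacobian of $D$ is isogenous to a product of two elliptic curves with multiplication by $\mathbf Q(\omega)$. Since $2$ is inert in this field, $D$ is a curve of genus $2$ and $2$-rank $0$.

By the Deuring–Shafarevich formula, the hyperelliptic covering $D\to\mathbf P^1$ has exactly one branch point. The automorphism $\tau$ induces an automorphism of order $3$ of $\mathbf P^1$ fixing this point. So we can write $D$ as $y^2+y=\varphi(x)$, where $\varphi$ is a polynomial of degree $5$ and $\tau$ multiplies $x$ by a primitive cube root of unity $\bar\omega$.

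Since $x\mapsto\bar\omega x$ lifts to $D$, we have $\varphi(\bar\omega x)-\varphi(x)=b^2+b$ for a rational function $b$, which must be a polynomial. The left side has degree $5$, while the right side is constant or has even degree. This is a contradiction. ∎

**Theorem 3.6.**

1. *Let $p$ and $\ell$ be distinct primes. There is a smooth complex projective surface $X$ such that $\pi_1(X)^{(\ell)}$ is not the pro-$\ell$ fundamental group of any normal proper variety over an algebraically closed field of characteristic $p$.*
2. *Let $S$ be any finite set of primes. There is a smooth complex projective surface $X$ such that, for every prime $p$, the group $\pi_1(X)^{(p')}$ belongs to $\mathcal P(p)$ if and only if $p\notin S$.*

*Proof.* (1) Take a surface with fundamental group $\Gamma(C,G)$, where $(C,G)$ is the pair of Proposition 3.2. The assertion is Corollary 2.6 (1) with $\Gamma'=1$.

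(2) If $S$ contains an odd prime, let $\Gamma_2=\Gamma(C,G)$ for the pair that Proposition 3.4 attaches to $S-\{2\}$. Otherwise put $\Gamma_2=1$. If $2\in S$, let $\Gamma_3=\Gamma(C,G)$ for the pair of Proposition 3.5. Otherwise put $\Gamma_3=1$. Take a surface $X$ with $\pi_1(X)=\Gamma_2\times\Gamma_3$.

By Corollary 2.6 (2), we have
$$\operatorname{Bad}(\Gamma_2)\subset S-\{2\},\qquad \operatorname{Bad}(\Gamma_3)\subset S\cap\{2\}.$$
The class $\mathcal P(p)$ is closed under products, so $\operatorname{Bad}(\pi_1(X))\subset S$.

Conversely, let $p\in S$. Put $\ell=2$ if $p$ is odd, and $\ell=3$ if $p=2$. A smooth projective variety in characteristic $p$ with prime-to-$p$ fundamental group $\pi_1(X)^{(p')}$ would have pro-$\ell$ fundamental group $(\Gamma_2\times\Gamma_3)^{(\ell)}$. This is excluded by Corollary 2.6 (1). ∎

**Remark 3.7.**

1. Let $X$ be as in Theorem 3.6 (1). By the specialization theorem, no smooth proper variety over a $p$-adic field with geometric fundamental group $\widehat{\pi_1(X)}$ has potentially good reduction. Bad reduction at $p$ can therefore be forced by the topology alone.
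2. By the proof of Theorem 3.6 (2), the classes of pro-$2$ fundamental groups of smooth projective varieties in two distinct odd characteristics are never contained in one another.
3. The surface in Theorem 3.6 (1) depends on $\ell$. We do not know whether one surface can serve for all $\ell\ne p$.
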